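\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bz}{\mathbf z}
\newcommand{\bk}{\mathbf k}
\newcommand{\by}{\mathbf y}
\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
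\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}

\title[Failure of the inviscid limit toward strong planar shocks]
{Failure of the inviscid limit toward strong planar shocks for 3D barotropic Navier-Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the vanishing viscosity limit of the barotropic Navier-Stokes system on $\R\times\T^2$, with constant viscosity coefficients and no external force. We show that this limit does not select strong planar shocks in the energy class. For Riemann data whose velocity drop exceeds an explicit threshold, we construct smooth, uniformly bounded solutions whose initial values converge strongly to the Riemann data, but which do not converge, even weakly, to the Riemann solution. The density converges strongly to a continuous self-similar profile, and the velocity generates a Young measure with two atoms: the colliding gases pass through each other and no shock forms. The result holds for every $\gamma>1$ and covers both composite waves of two strong shocks and single strong shocks. The main part of the proof is a shadowing theorem for thin Euler flows that requires no stability assumption.
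\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

This paper concerns the 3D barotropic Navier-Stokes equations with small viscosity:
\begin{equation}\label{NS}
\begin{cases}
\pa_t\rho+\dv(\rho\bu)=0,\\
\pa_t(\rho\bu)+\dv(\rho\bu\otimes\bu)+\nabla p(\rho)=\nu\big(\mu\Delta\bu+(\mu+\lambda)\nabla\dv\bu\big),
\end{cases}
\qquad x\in\Omega:=\R\times\T^2 .
\end{equation}
Here $\T=\R/\mathbb Z$ and $p(\rho)=\rho^\gamma$ with $\gamma>1$. The constants $\mu>0$ and $\lambda\ge-2\mu/3$ are fixed, and $\nu\to0$. We write $c(\rho)=\sqrt{p'(\rho)}$ for the sound speed, $h(\rho)=\frac{\gamma}{\gamma-1}\rho^{\gamma-1}$ for the enthalpy, and $\be=(1,0,0)$.

For $\nu=0$, \eqref{NS} is the Euler system. Consider the Riemann data
\begin{equation}\label{Rdata}
(\rho,\bu)|_{t=0}=(\rho_0^R,u_0^R\be),\qquad (\rho_0^R,u_0^R)=(\rho_\pm,u_\pm)\ \text{ for }\pm x_1>0,\qquad \rho_\pm>0 .
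\end{equation}
If $u_->u_+$, the planar self-similar entropy solution $(\rho^R,u^R)(x_1/t)$ contains at least one shock. In several dimensions the entropy inequality does not single out this solution, since convex integration yields infinitely many others \cite{CDK,CK}. It is therefore natural to ask whether viscosity does:

\smallskip
\emph{If the initial data of \eqref{NS} converge to \eqref{Rdata} in the energy norm as $\nu\to0$, must the solutions converge to the Riemann solution?}
\smallskip

In one dimension, for weak shocks and suitable density-dependent viscosities, the answer is yes. This was proved by Kang-Vasseur \cite{KV} with the method of $a$-contraction with shifts, and extended to small BV solutions by Chen-Kang-Vasseur \cite{CKV}. For large one-dimensional data, the limit is strong by Chen-Perepelitsa \cite{CP}.

In several dimensions, Wang-Wang \cite{WW} proved the time-asymptotic stability of a weak planar viscous shock on $\Omega$. Kang-Lee \cite{KL}, whose paper is our starting point, proved it for a composite wave of two weak shocks. See also Huang-Xu \cite{HX} for the heat-conducting system on $\R^3$. These results concern fixed viscosity and perturbations that are small in a Sobolev space. Inviscid limits toward multi-dimensional shocks are known for well-prepared data \cite{GMWZ,Wang}. The work closest to the question above is that of Chen-Cheng-Vasseur-Wang \cite{CCVW}. For viscosity proportional to the density, they show that a weak planar shock is the unique inviscid limit, provided the non-planar part of the data is exponentially small in a power of $1/\nu$. In the opposite direction, Elling \cite{Ell} found numerically that a thin filament can trigger a self-similar ``carbuncle'' which destroys a planar shock. We know of no rigorous negative answer for smooth solutions of the unforced system.

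We prove that the answer is no for strong shocks. Our only assumption is
\begin{equation}\label{strong}
u_--u_+\ge5c_\sharp,\qquad\text{where}\quad c_\sharp^2:=\max\{p'(\rho_\sharp),h(\rho_\sharp)\},\quad \rho_\sharp:=\tfrac43(\rho_-+\rho_+).
\end{equation}
The limit is described by two streams that occupy the same space and share one pressure:
\begin{equation}\label{two}
\pa_t\rho_i+\pa_{x_1}(\rho_iu_i)=0,\qquad \pa_tu_i+\pa_{x_1}\big(\tfrac12u_i^2+h(\rho_1+\rho_2)\big)=0,\qquad i=1,2 .
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{strong}. Then \eqref{two} has a self-similar solution $(\rho_i^*,u_i^*)(x_1/t)$ with continuous profiles, $\rho_i^*\ge0$ and $u_1^*>u_2^*$, such that
\[
(\rho_1^*,u_1^*,\rho_2^*)=(\rho_-,u_-,0)\ \text{ near }-\infty,\qquad (\rho_2^*,u_2^*,\rho_1^*)=(\rho_+,u_+,0)\ \text{ near }+\infty,
\]
and $\rho_1^*\ge\rho_-$, $\rho_2^*\ge\rho_+$ on an open interval. Put $\rho^*=\rho_1^*+\rho_2^*$.

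For every $T>0$ and all small $\nu>0$, there is a smooth solution $(\rho^\nu,\bu^\nu)$ of \eqref{NS} on $[0,T]\times\Omega$ such that
\begin{equation}\label{m1}
C^{-1}\le\rho^\nu\le C,\qquad|\bu^\nu|\le C,
\end{equation}
with $C$ independent of $\nu$, and such that, as $\nu\to0$,
\begin{gather}
\|(\rho^\nu,\bu^\nu)(0)-(\rho_0^R,u_0^R\be)\|_{L^q(\Omega)}\to0\qquad\text{for }2\le q<\infty,\label{m2}\\
\sup_{0<t\le T}\|\rho^\nu(t)-\rho^*(x_1/t)\|_{L^2(\Omega)}\to0,\label{m3}\\
\rho^\nu\Phi(\bu^\nu)\overset{*}{\rightharpoonup}\rho_1^*\Phi(u_1^*\be)+\rho_2^*\Phi(u_2^*\be)\quad\text{in }L^\infty((0,T)\times\Omega),\ \text{ for all }\Phi\in C(\R^3).\label{m4}
\end{gather}
Moreover, $\nu\int_0^T\!\int_\Omega|\nabla\bu^\nu|^2\to0$.
\end{theorem}

\begin{remark}
1. For fixed $\rho_\pm$ and large $u_--u_+$, \eqref{strong} holds and the Riemann solution consists of two shocks. For a single shock, $(u_--u_+)^2=(p(\rho_-)-p(\rho_+))(\rho_+^{-1}-\rho_-^{-1})$, so \eqref{strong} holds once the compression ratio exceeds a constant depending only on $\gamma$. In the latter case the viscous profiles converge to the shock, so the same Riemann data have two different inviscid limits.

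2. Since $\rho^*$ is continuous and $\rho^R$ is not, $\rho^\nu$ does not converge to $\rho^R$ in the sense of distributions. Shifts do not help. A pattern of one or two shocks takes its density values in a finite set $E$, however the fronts are shifted or bent, whereas by \eqref{m3}
\[
\lim_{\nu\to0}\int_\Omega\operatorname{dist}(\rho^\nu(t,x),E)^2dx=t\int_\R\operatorname{dist}(\rho^*(\sigma),E)^2d\sigma>0 .
\]
Hence no $L^2$ stability estimate up to shifts can hold uniformly in $\nu$ for these waves.

3. By \eqref{m4}, no subsequence of $\bu^\nu$ converges almost everywhere. Thus strong convergence of the data, uniform bounds and absence of vacuum do not give compactness in the inviscid limit. The weak limit is not even a weak solution of the Euler system: its momentum flux contains the nonconstant Reynolds stress $\rho_1^*\rho_2^*(u_1^*-u_2^*)^2\,\be\otimes\be/\rho^*$.

4. Our solutions do not depend on $x_3$, so the theorem also holds in 2D. The data are specially chosen, and we obtain no rate in \eqref{m2}. The constant $5$ is not optimized, but some strength is needed to make \eqref{two} hyperbolic. We do not settle the question for weak shocks.
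\end{remark}

\begin{remark}
We arrange the two gases in thin layers of period $\e$ which slide past each other. As $\e\to0$, such flows obey hydrostatic equations of Benney type \cite{Ben}, and \eqref{two} is a multi-stream reduction as in Zakharov \cite{Zak}. An expansion in $\e$ solves the Euler system up to a force of size $O(\e^\infty)$. The difficulty is to remove this force. Shear instabilities can amplify errors by $e^{Ct/\e}$, and hydrostatic limits are known to fail in general for this reason (see \cite{Bre,HN}).

We therefore leave the initial data free. By duality, the obstruction to a polynomial bound for the linearized problem is an approximate solution of the adjoint problem that vanishes at both $t=0$ and $t=T$. Conservation of wave action \cite{BG} confines such obstructions to polynomially bounded frequencies. We then show that the derivative of the linearized operator with respect to $\e^2$ has a sign on them, so they cannot exist for all small $\e$.

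Several tools are borrowed. Avoiding resonant values of a singular parameter by monotonicity follows Malchiodi-Montenegro \cite{MM}. The analytic treatment of many streams is in the spirit of Grenier \cite{Gre} and of the theory of weakly hyperbolic equations \cite{DS}. The auxiliary damping of low modes in Section \ref{sec:7} resembles nudging \cite{AOT}.
\end{remark}

Section \ref{sec:2} solves the Riemann problem for \eqref{two} and reduces Theorem \ref{thm:main} to a statement on the Euler system. Section \ref{sec:3} deduces that statement from two propositions. The first, on approximate solutions, is proved in Section \ref{sec:4}. The second, the shadowing theorem, is proved in Sections \ref{sec:5}--\ref{sec:7}. An algebraic computation is left to the Appendix.

\section{Reformulation of the main result}\label{sec:2}

\subsection{The two-stream Riemann problem}
Write $x$ for $x_1$, $\rho_i=s_i^2$ and $\rho=s_1^2+s_2^2$. We use \eqref{two} in the form
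\begin{equation}\label{twos}
\pa_ts_i+u_i\pa_xs_i+\tfrac12s_i\pa_xu_i=0,\qquad\pa_tu_i+u_i\pa_xu_i+\pa_xh(\rho)=0 ,
\end{equation}
with the unknowns ordered as $(s_1,u_1,s_2,u_2)$.

\begin{lemma}\label{lem:hyp}
Near each point of $\mathcal O:=\{s_1,s_2\ge0,\ \rho>0,\ u_1-u_2>2c(\rho)\}$, the matrix of \eqref{twos} has a smooth basis of real eigenvectors.
\end{lemma}

\begin{proof}
If $s_1s_2\ne0$, the eigenvalues are the roots $\sigma$ of
\begin{equation}\label{disp}
\sum_{j=1}^2\frac{\rho_j}{(u_j-\sigma)^2}=\frac1{h'(\rho)} .
\end{equation}
Since $\rho h'=c^2$, the left side is smaller than the right at $\sigma=\frac{u_1+u_2}2$. So there are four simple roots
\begin{equation}\label{order}
\sigma_1<u_2<\sigma_2<\tfrac{u_1+u_2}2<\sigma_3<u_1<\sigma_4 .
\end{equation}
Writing $\sigma_3$ or $\sigma_4$ as $\sigma=u_1\mp s_1k$ with $k>0$, equation \eqref{disp} and the corresponding eigenvector become
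\begin{equation}\label{eig}
\frac1{k^2}+\frac{\rho_2}{(\sigma-u_2)^2}=\frac1{h'},\qquad\Big(1,\ \mp2k,\ \frac{s_1s_2k^2}{(\sigma-u_2)^2},\ \frac{2s_1k^2}{\sigma-u_2}\Big).
\end{equation}
By the implicit function theorem, both values of $k$ extend smoothly across $s_1=0$ and stay positive. There the two vectors remain independent, and the other eigenvalues $u_2\pm c$ are simple. The case $s_2=0$ is symmetric.
\end{proof}

\begin{lemma}\label{lem:riem}
Under \eqref{strong}, there is a self-similar solution $(\rho_i^*,u_i^*)$ as in Theorem \ref{thm:main}. Moreover, there are constants $\sigma_\pm$ and, for each $\delta\in(0,1]$, a smooth solution of \eqref{twos} for $t\ge0$, with values in a fixed compact subset of $\mathcal O$, such that
\[
(\rho_1,u_1,\rho_2,u_2)=\begin{cases}(\rho_-,u_-,0,\sigma_-),&x\le\sigma_-t-\delta,\\(0,\sigma_+,\rho_+,u_+),&x\ge\sigma_+t+\delta,\end{cases}
\]
and $\sup_{t>0}\|(\rho_i,u_i)(t)-(\rho_i^*,u_i^*)(\cdot/t)\|_{L^2(\R)}\to0$ as $\delta\to0$.
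\end{lemma}

\begin{proof}
Take a middle state in the box
\[
\rho_1\in[\rho_-,e^{1/4}\rho_-],\quad u_1\in[u_--\tfrac{c_\sharp}2,u_-],\quad\rho_2\in[\rho_+,e^{1/4}\rho_+],\quad u_2\in[u_+,u_++\tfrac{c_\sharp}2].
\]
Since $e^{1/4}<4/3$, we have there $u_1-u_2\ge4c_\sharp$, $c\le c_\sharp$ and $h\le c_\sharp^2$. Follow the integral curve of the third eigenvector in the direction of decreasing $s_1$. By \eqref{eig}, along this curve
\begin{equation}\label{curve}
\frac{dh}{ds_1}=2s_1k^2,\qquad\frac{du_j}{dh}=-\frac1{u_j-\sigma_3},\qquad\frac{d\log\rho_j}{dh}=\frac1{(u_j-\sigma_3)^2}.
\end{equation}
Thus $h$, $c$, $u_2$ and $\rho_2$ decrease, while $u_1$ increases. By \eqref{order}, $\sigma_3-u_2\ge2c_\sharp$ throughout. So the total drops $a_2$ of $\log\rho_2$ and $b_2$ of $u_2$ satisfy $0\le a_2\le\frac14$ and $0\le b_2\le\frac{c_\sharp}2$, and $k^2\le\frac43h'$ stays bounded. The curve therefore remains in $\mathcal O$ and reaches $s_1=0$, and $a_2,b_2$ depend continuously on the middle state.

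Symmetrically, the curve of the second family reaches $s_2=0$, with a drop $a_1\in[0,\frac14]$ of $\log\rho_1$ and a gain $b_1\in[0,\frac{c_\sharp}2]$ of $u_1$. By Brouwer's theorem, the map sending the middle state to
\[
(\rho_-e^{a_1},\ u_--b_1,\ \rho_+e^{a_2},\ u_++b_2)
\]
has a fixed point. For it, the two curves end at the required states. We let $\sigma_+$ be the final value of $u_1$ on the third curve, and $\sigma_-$ that of $u_2$ on the second.

Regard $\rho$ as a function of $h$ and differentiate \eqref{disp} along \eqref{curve}. With the Cauchy-Schwarz inequality,
\[
2\frac{d\sigma_3}{dh}\sum_j\frac{\rho_j}{(u_j-\sigma_3)^3}=\rho_{hh}-3\sum_j\frac{\rho_j}{(u_j-\sigma_3)^4}\le(2-\gamma-3)\frac{\rho_h^2}{\rho}<0 .
\]
The sum on the left is positive, because the left side of \eqref{disp} is strictly convex on $(u_2,u_1)$. Hence $\sigma_3$ increases strictly to $\sigma_+$ as $s_1$ decreases to $0$. The two curves thus define continuous centered rarefaction waves, separated by the middle state. This is $(\rho_i^*,u_i^*)$.

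Finally, take smooth data that equal the middle state near $x=0$, and run monotonically along the second curve on $[-\delta,0]$ and along the third on $[0,\delta]$. The characteristics of each simple wave spread out, and the two waves move apart. So the solution is smooth for all $t\ge0$. Each value is taken within distance $\delta$ of its position in the centered wave, which gives the convergence.
\end{proof}

\subsection{Statement for the Euler system}
Fix smooth functions $\underline\rho>0$ and $\underline u$ of $x_1$, equal to $\rho_\pm$ and $u_\pm$ for $\pm x_1\ge1$.

\begin{theorem}\label{thm:euler}
Assume \eqref{strong} and let $T>0$. There is a sequence of solutions of the Euler system in $(\underline\rho,\underline u\be)+C^\infty([0,T];H^\infty(\Omega))$ which satisfies \eqref{m1}--\eqref{m4}.
\end{theorem}

This implies Theorem \ref{thm:main} by the classical inviscid limit for smooth flows. Indeed, fix the $n$-th Euler solution $(\rho,\bu)$ and solve \eqref{NS} with the same data. Let $E$ be the symmetrized $H^4$ energy of the difference. As long as $E$ is small, the estimate for symmetric hyperbolic systems \cite[Chapter 2]{Maj}, with one integration by parts in the viscous term, gives
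\[
E'+c_n\nu\|\nabla(\bu^\nu-\bu)\|_{H^4}^2\le C_n(E+\nu^2),\qquad E(0)=0 .
\]
So the viscous solution exists on $[0,T]$ for small $\nu$, is smooth, and converges to $(\rho,\bu)$ in $C([0,T];H^4)$. It remains to let $n=n(\nu)\to\infty$ slowly enough.

\section{Main propositions for proof of Theorem \ref{thm:euler}}\label{sec:3}

\subsection{Thin periodic flows}
From now on $(x,y)\in\R\times\T$, $\nabla=(\pa_x,\pa_y)$, $\bu=(u,v)$ and $D_t=\pa_t+\bu\cdot\nabla$. Put $\theta=\e^2$ and $G=\diag(1,\theta)$. The field $(\rho,u,\e v,0)(t,x_1,x_2/\e)$ solves the Euler system if and only if $U=(\rho,u,v)$ solves
\begin{equation}\label{thin}
\cF_\theta(U):=\big(\pa_t\rho+\dv(\rho\bu),\ GD_t\bu+\nabla h(\rho)\big)=0 .
\end{equation}
The case $\theta=0$ is the hydrostatic system. A triple of functions is called \emph{symmetric} if it is real, its first two components are even in $y$, and the third is odd. Let $\cH$ be the space of symmetric triples in $C^\infty([0,T];H^\infty(\R\times\T))$, and let $\underline U=(\underline\rho,\underline u,0)$.

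\begin{definition}\label{def:adm}
A family $U^\theta=(\rho^\theta,u^\theta,v^\theta)$, $0\le\theta\le\theta_0$, is \emph{admissible} if:
\begin{enumerate}
\item $\theta\mapsto U^\theta-\underline U$ is a smooth map into $\cH$, and $\inf\rho^\theta>0$;
\item $\cF_\theta(U^\theta)=O(\theta^N)$ in $\cH$ for every $N$;
\item with $L_\theta:=\cF_\theta'(U^\theta)$, the pairs $(F_0,F_1)$ such that $(F_0,F_1,0)\in L_0\cH$ are dense among the pairs of functions in $L^2((0,T)\times\R\times\T)$ that are even in $y$.
\end{enumerate}
\end{definition}

The third equation in \eqref{thin} shows that $\rho^0$ does not depend on $y$. Hence $\pa_y\rho^\theta=O(\theta)$.

\subsection{Main propositions}

\begin{proposition}\label{prop:app}
Assume \eqref{strong}. There is a sequence of admissible families whose leading terms satisfy $C^{-1}\le\rho^0\le C$ and $|u^0|\le C$ uniformly, and along which
\begin{gather*}
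\sup_{0<t\le T}\|\rho^0(t)-\rho^*(\cdot/t)\|_{L^2(\R)}+\|u^0(0)-u_0^R\|_{L^2(\R\times\T)}\to0,\\
\int_\T\rho^0\Phi(u^0)\,dy\to\sum_i\rho_i^*\Phi(u_i^*)\quad\text{in }L^1_{\rm loc}([0,T]\times\R),\quad\text{for all }\Phi\in C(\R).
\end{gather*}
\end{proposition}

\begin{proposition}[Shadowing]\label{prop:sh}
For every admissible family, there is a sequence $\theta\to0$ along which \eqref{thin} has an exact solution $U\in\underline U+\cH$ with $\sup_{0\le t\le T}\|U-U^\theta\|_{H^4}\le\theta$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:euler}}
Fix a family from Proposition \ref{prop:app}, take $U$ from Proposition \ref{prop:sh}, and let $n=\lfloor1/\e\rfloor$. By scale invariance,
\[
(\rho,u,\e v,0)(n\e t,\ n\e x_1,\ nx_2)
\]
is a smooth Euler solution on $[0,T]\times\Omega$. Let $\theta\to0$, so that $n\e\to1$. Then the density tends to $\rho^0$ in $C([0,T];L^2)$. The $L^2$ distance of the initial velocity from $u_0^R\be$ tends to $\|u^0(0)-u_0^R\|_{L^2}$. By periodic averaging, the left side of \eqref{m4} tends weakly-$*$ to $\int_\T\rho^0\Phi(u^0\be)\,dy$. For small $\theta$, \eqref{m1} holds with a constant independent of the family.

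A diagonal choice, using countable dense sets of functions $\Phi$ and of test functions, gives \eqref{m3}, \eqref{m4}, and \eqref{m2} for $q=2$. The other values of $q$ follow from \eqref{m1}. \qed

\subsection{Notations}
In Sections \ref{sec:5}--\ref{sec:7} an admissible family is fixed, $\theta$ is small, and we drop the index $\theta$. Constants $C$, exponents $K$ and bounds $O(1)$ may depend on the family and change from line to line, but do not depend on $\theta$. We write $O(\theta^\infty)$ for $O(\theta^N)$ for all $N$. At a fixed time, $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and product of $L^2(\R\times\T)$. In space-time, $\|\cdot\|_m$ is the norm of $L^2(0,T;H^m)$ and $\langle\cdot,\cdot\rangle$ is the $L^2$ product. We also write $\langle\ell\rangle=(1+|\ell|^2)^{1/2}$.

\section{Proof of Proposition \ref{prop:app}}\label{sec:4}

The streams of Lemma \ref{lem:riem} correspond to layers separated by vortex sheets. We have to smooth out the sheets and then expand in $\theta$.

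\subsection{Labels for the layers}
Let $b\in\T$, let $\beta(t,x,b)$ be a given function that is odd in $b$, and put $\cD=\pa_t+u\pa_x+\beta\pa_b$. Consider the system
\begin{equation}\label{lay}
\begin{aligned}
&\cD s+\tfrac12(u_x+\beta_b)s=0,&\qquad&\cD u+h(\rho)_x+\theta Y_x\cD^2Y=0,\\
&h(\rho)_b+\theta Y_b\cD^2Y=0,&&\rho Y_b=s^2,
\end{aligned}
\end{equation}
where $s,u,\rho$ are even in $b$, and $Y-b$ is odd and periodic. If $Y_b>0$, set $y=Y(t,x,b)$ and $v=\cD Y$. By the chain rule,
\[
D_t=\cD,\qquad\dv\bu=u_x+\beta_b+\frac{\cD Y_b}{Y_b},\qquad\nabla h=\Big(h_x-\frac{Y_x}{Y_b}h_b,\ \frac{h_b}{Y_b}\Big).
\]
So \eqref{lay} implies \eqref{thin}, whatever $\beta$ is. For $\theta=0$ it reduces to
\begin{equation}\label{lay0}
\cD s+\tfrac12(u_x+\beta_b)s=0,\qquad\cD u+h(\rho)_x=0,\qquad\rho=\int_\T s^2db,
\end{equation}
with $Y=\rho^{-1}\int_0^bs^2$. The linearization of \eqref{lay0} in $(s,u)$ is
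\begin{equation}\label{lin0}
\begin{aligned}
\cM(\alpha,w)&=\cT(\alpha,w)+\Big(0,\ \pa_x\Big(2h'\int_\T s\alpha\,db\Big)\Big),\\
\cT(\alpha,w)&=\big(\cD\alpha+\tfrac12(u_x+\beta_b)\alpha+s_xw+\tfrac12sw_x,\ \ \cD w+u_xw\big).
\end{aligned}
\end{equation}

\subsection{A solution with massless transition layers}
Fix $\delta$ and the smooth solution of Lemma \ref{lem:riem}. For $x\ge\sigma_+t+1$, the first stream has no mass and $h(\rho)$ is constant. In this region we replace $u_1$ by the solution of Burgers' equation whose data equal $\sigma_+$ for $x\le3$, equal $u_+$ for large $x$, and have slope at most $1/(2T)$ in modulus. Call the result $\tilde u_1$. Let $\psi_1=\psi(x-\sigma_+t)$, where $\psi$ is smooth, $\psi=1$ on $(-\infty,2]$ and $\psi=0$ on $[3,\infty)$. Define $\tilde u_2$ and $\psi_2$ symmetrically.

Then $(s_i,\tilde u_i)$ solves \eqref{twos} on $[0,T]$, and $d:=\tilde u_1-\tilde u_2$ has compact support. With $D_i=\pa_t+u_i\pa_x$,
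\begin{equation}\label{cut}
\psi_i=1\text{ near }\operatorname{supp}s_i,\qquad\tilde u_i=u_i\text{ on }\operatorname{supp}\psi_i,\qquad D_i\psi_i=0 .
\end{equation}

Let $I_1=[-\frac18,\frac18]$ and $I_2=[\frac38,\frac58]$. Choose smooth even functions $e_i\ge0$ on $\T$, supported in $I_i$, with $\int e_i^2=1$. On $(\frac18,\frac38)$ put
\[
\zeta(b)=-\exp\Big(\frac{-1}{(b-\frac18)(\frac38-b)}\Big),\qquad\chi(b)=\Big(1+\exp\Big(-\int_{1/4}^b\frac1\zeta\Big)\Big)^{-1}.
\]
Extend $\zeta$ as an odd function vanishing on $I_1\cup I_2$, and $\chi$ as an even function equal to $1$ on $I_1$ and $0$ on $I_2$. Both are smooth, and $\zeta\chi'=\chi(1-\chi)$. Define
\begin{equation}\label{base}
\bar s=s_1e_1+s_2e_2,\qquad\bar u=\chi\tilde u_1+(1-\chi)\tilde u_2,\qquad\bar\beta=\zeta d_x .
\end{equation}
This solves \eqref{lay0} with $\beta=\bar\beta$. The first equation is \eqref{twos} on each $I_i$, and is trivial elsewhere. The second holds because
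\[
\bar u_t+\bar u\bar u_x+h_x=-\chi(1-\chi)dd_x=-\bar\beta\bar u_b .
\]

At this solution $\cM$ has a triangular structure. For $\by=(\alpha_i,w_i)_{i=1,2}$ depending on $(t,x)$, define
\begin{gather*}
\mathsf m(\alpha,w)=\Big(\psi_i\int e_i\alpha\,db,\ \psi_i\int e_i^2w\,db\Big)_{i=1,2},\qquad\Pi\by=\Big(0,\ \pa_x\big(2h'(s_1\alpha_1+s_2\alpha_2)\big)\Big),\\
\cT'\by=\Big(D_i\alpha_i+\tfrac12(u_i)_x\alpha_i+(s_i)_xw_i+\tfrac12s_i(w_i)_x,\ \ D_iw_i+(u_i)_xw_i\Big)_{i=1,2},\qquad\cS=\cT'+\mathsf m\Pi .
\end{gather*}
By \eqref{cut},
\begin{equation}\label{tri}
\cM=\cT+\Pi\mathsf m,\qquad\mathsf m\cT=\cT'\mathsf m .
\end{equation}
Each of $\cT$ and $\cT'$ is inverted by solving two transport equations in succession.

The system $\cS$ is smoothly symmetrizable. Indeed, where $\psi_1=\psi_2=1$ its matrix is that of Lemma \ref{lem:hyp}. Near any other point one stream vanishes identically, say $s_1=0$, and then $\psi_2=1$. There the coordinate vectors of $\alpha_1$ and $w_1$ are eigenvectors for $u_1$, and the other eigenvalues $u_2\pm c$ are simple. A partition of unity glues the local symmetrizers.

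\subsection{Perturbation to positive mass}
In this subsection, constants may depend on $\delta$ and $T$ but not on the small parameter $r>0$. Let $J_r$ be the Fourier multiplier $\jmath(rD_x)\jmath(rD_b)$, where $\jmath\in C_c^\infty(-1,1)$ is even and equals $1$ near $0$. For the smooth functions above, $J_rf-f=O(r^\infty)$ in every $H^k$. Put
\[
e_{i,r}=\frac{J_re_i+r^{14}}{\|J_re_i+r^{14}\|_{L^2(\T)}},\qquad s_r=\sum_i(J_rs_i)e_{i,r},\qquad u_r=J_r\bar u,\qquad\beta=J_r\bar\beta,\qquad\rho_r=\int_\T s_r^2db .
\]
This fixes $\beta$. For small $r$ we have $\inf s_r>0$. Also $\rho_r-\underline\rho$ and $u_r-\underline u$ lie in $H^\infty$.

Let $\Lambda=\langle D_{x,b}\rangle$ and $\kappa(t)=\vartheta re^{-\Gamma t}$, where $\vartheta\in[\frac12,1]$ and $\Gamma$ is fixed below. We use the norms
\[
\|z\|_{\cY}=\|e^{\kappa\Lambda}z\|_{L^\infty H^2\cap L^2H^{5/2}},\qquad\|F\|_{\cY'}=\|e^{\kappa\Lambda}F\|_{L^2H^{3/2}} .
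\]
Let $\cG$ be the algebra of smooth functions $f$ such that $e^{\kappa\Lambda}\pa_t^jf\in L^\infty L^2$ for all $j$ and all $\vartheta<1$. It is closed under differentiation.

\begin{lemma}\label{lem:an}
For suitable $\Gamma$ and all small $r$, \eqref{lay0} has an even solution $(s,u)\in(s_r,u_r)+\cG^2$ on $[0,T]$, with $\inf s>0$ and $\|(s-s_r,u-u_r)\|_{L^\infty H^2}\le Cr^4$. At this solution, $\cM z=F$ has an even solution $z\in\cG^2$ for every even $F\in\cG^2$.
\end{lemma}

\begin{proof}
Evaluate $\cM$ and $\cT$ at $(s_r,u_r)$. In $\mathsf m$, $\Pi$ and $\cT'$, replace $s_i,u_i,\psi_i$ by their images under $J_r$, $e_i$ by $e_{i,r}$, and $h'$ by $h'(\rho_r)$. Keep $\cS=\cT'+\mathsf m\Pi$. All coefficients change by $O(r^{14})$ in every $C^k$.

\medskip\noindent$\bullet$ \textbf{(Coefficients).}
Each coefficient is a finite sum of products $a(t,x)e(b)$ of bounded functions. The Fourier transforms of $a_x$ and $e$ are integrable (or summable) against $e^{2r|\xi|}\langle\xi\rangle^k$ for each $k$, uniformly in $r$. For functions with spectrum in $|\xi|\le C/r$ this is clear. For powers of $\rho_r$ it follows by shifting the contour: on $|\operatorname{Im}x|\le2r$, the function $\rho_r$ stays within $O(r)$ of its real values, and $\pa_x\rho_r$ is bounded in every $H^k$.

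The symbol of $\Lambda$ is $1$-Lipschitz, so $|e^{\kappa(\Lambda(\xi)-\Lambda(\xi'))}-1|\le\kappa|\xi-\xi'|e^{\kappa|\xi-\xi'|}$. Treating the factors $a$ and $e$ in turn, we find that each coefficient $a$ satisfies
\begin{equation}\label{comm}
\|e^{\kappa\Lambda}(az)-ae^{\kappa\Lambda}z\|_{H^k}\le C_k\kappa\|e^{\kappa\Lambda}z\|_{H^k}\qquad\text{for }0\le\kappa\le2r .
\end{equation}
If moreover $a=O(r^{14})$ in every $C^k$, interpolation between the weights $1$ and $e^{2\kappa\Lambda}$ shows that multiplication by $a$ has norm $O(r^7)$ for $\kappa\le r$. Thus the two identities \eqref{tri} now hold up to operators of norm $O(r^7)$ from $\cY$ to $\cY'$. (Time derivatives cancel exactly in them.) By the same interpolation, the residual of $(s_r,u_r)$ in \eqref{lay0} is $O(r^7)$ in $\cY'$.

\medskip\noindent$\bullet$ \textbf{(Hyperbolic blocks).}
Let $P$ be $\cS$ or one of the transport operators, and let $P^0$ be the same operator before regularization. If $Pz=F$, then by \eqref{comm} the function $Z=e^{\kappa\Lambda}z$ satisfies
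\[
P^0Z+\Gamma\kappa\Lambda Z=e^{\kappa\Lambda}F+\mathcal EZ,\qquad\|\mathcal EZ\|_{H^{3/2}}\le C(\kappa+r^{14})\|Z\|_{H^{5/2}},
\]
with $C$ independent of $\Gamma$. In the $H^2$ energy estimate with the symmetrizer of $P^0$, G\aa rding's inequality gives the good term $c_0\Gamma\kappa\|Z\|_{H^{5/2}}^2$. It absorbs $\mathcal E$ if $\Gamma$ is large and then $r$ is small. By Friedrichs' method, the problem $Pz=F$, $z(0)=0$ has a unique solution in $\cY$, and $\|z\|_\cY\le Cr^{-1}\|F\|_{\cY'}$. Hence, from $\cY'$ to $\cY$,
\[
\|\cS^{-1}\|\le Cr^{-1},\qquad\|\cT^{-1}\|+\|(\cT')^{-1}\|\le Cr^{-2}.
\]

\medskip\noindent$\bullet$ \textbf{(Right inverse).}
Given $F$, set $\by=\cS^{-1}\mathsf mF$ and $z=\cT^{-1}(F-\Pi\by)$. Then $\|z\|_\cY\le Cr^{-3}\|F\|_{\cY'}$, and
\[
\cT'(\mathsf mz-\by)=(\cT'\mathsf m-\mathsf m\cT)z,\qquad\cM z-F=\Pi(\mathsf mz-\by)+(\cM-\cT-\Pi\mathsf m)z .
\]
So $\|\cM z-F\|_{\cY'}\le Cr^{-2+7-3}\|F\|_{\cY'}$. A Neumann series gives a right inverse of $\cM$, of norm $O(r^{-3})$ and with zero initial values.

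\medskip\noindent$\bullet$ \textbf{(Conclusion).}
By the product estimates in the weighted Sobolev spaces and the binomial series for $h$, the nonlinear remainder $Q$ of \eqref{lay0} satisfies
\[
\|Q(z)-Q(z')\|_{\cY'}\le C(\|z\|_\cY+\|z'\|_\cY)\|z-z'\|_\cY
\]
near $0$. The contraction principle, with $\vartheta=1$, gives a solution at distance $O(r^4)$ from $(s_r,u_r)$ in $\cY$, with the same initial values. The transport equation for $s$ then gives $\inf s>0$.

The linearization at this solution differs from $\cM$ by $O(r^4)$, so it also has a right inverse for each $\vartheta\in[\frac12,1]$. These right inverses agree, by uniqueness for the blocks. Decreasing $\vartheta$ gains any number of space derivatives, and the equations then give the time derivatives. All steps preserve evenness.
\end{proof}

\subsection{Expansion in $\theta$}
We solve \eqref{lay} by a formal series $\sum_k\theta^k(s,u,\rho,Y)^{(k)}$. The leading term is given by Lemma \ref{lem:an}, and the other terms will lie in $\cG$. Note that $\cD Y^{(0)}\in\cG$. Multiplication by $s^{(0)}$, $u^{(0)}$, $Y_b^{(0)}$, powers of $\rho^{(0)}$, or their derivatives preserves $\cG$.

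Suppose the terms of order less than $k$ are known. The third equation prescribes $\pa_b\rho^{(k)}$ as a known odd element of $\cG$, which has zero mean in $b$. The fourth equation is solvable for an odd periodic $Y^{(k)}$ exactly when its mean in $b$ holds. Since $\int_\T Y_b^{(0)}db=1$, these two conditions amount to
\[
\rho^{(k)}=2\int_\T s^{(0)}s^{(k)}db+(\text{a known even element of }\cG).
\]
The first two equations then read $\cM(s^{(k)},u^{(k)})=F$ with a known even $F\in\cG^2$. Lemma \ref{lem:an} solves this, and completes the induction.

By Borel's lemma, the series is the Taylor series of a smooth family with the same parities. For small $\theta$ we have $\inf Y_b>0$. Passing to the variable $y$ gives a family satisfying (1) and (2) of Definition \ref{def:adm}.

To check (3), take even $f,g\in\cG$ and solve $\cM z=(f,g)$. Let $U_\iota$ be the flow in the variables $(t,x,y)$ built from $(s,u)=(s^{(0)},u^{(0)})+\iota z$ through $\rho=\int s^2db$, $Y=\rho^{-1}\int_0^bs^2$ and $v=\cD Y$. Then $W=\pa_\iota U_\iota|_{\iota=0}$ lies in $\cH$, and
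\[
(L_0W)(t,x,Y^{(0)})=\big(2\rho^{(0)}f/s^{(0)},\ g,\ 0\big).
\]
Since $\cG$ is dense in $L^2$, (3) follows.

Finally, let $r\to0$ with $\delta$ fixed. Then $(s^{(0)},u^{(0)})\to(\bar s,\bar u)$ uniformly, and $u^{(0)}-\bar u$ and $\rho^0-s_1^2-s_2^2$ tend to $0$ in $L^\infty L^2$. Since $\rho^0dy=(s^{(0)})^2db$,
\[
\int_\T\rho^0\Phi(u^0)\,dy\to\sum_is_i^2\Phi(u_i),\qquad\iint\rho^0|u^0-u_0^R|^2dxdy\Big|_{t=0}\to\sum_i\int s_i^2|u_i-u_0^R|^2dx\Big|_{t=0}=O(\delta).
\]
The bounds on $\bar u$ and on $s_1^2+s_2^2$ do not depend on $\delta$. Letting $\delta\to0$ with $r=r(\delta)$ small enough, we obtain Proposition \ref{prop:app} from Lemma \ref{lem:riem}. \qed

\section{Estimates on high frequencies}\label{sec:5}

\subsection{Symmetric form}
Let $V=(\frac{2c}{\gamma-1},u,\e v)$ and $\nabla_\e=(\pa_x,\e^{-1}\pa_y)$. Number the components of a triple by $0,1,2$, and put
\[
\cA(\bk)=\begin{pmatrix}0&\bk^T\\\bk&0\end{pmatrix},\qquad\cN(V,V')=(V_1,V_2)\cdot\nabla_\e V'+\tfrac{\gamma-1}2V_0\,\cA(\nabla_\e)V' .
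\]
Then $\cF_\theta(U)=\diag(\rho/c,1,\e)\big(\pa_tV+\cN(V,V)\big)$. The linearization of $\pa_tV+\cN(V,V)$ at the admissible family is
\begin{equation}\label{cL}
\cL=\pa_t+\bu\cdot\nabla+c\,\cA(\nabla_\e)+B,\qquad BW=\cN(W,V)=(0,\e^{-1}u_yW_2,0)+O(1)W .
\end{equation}
Here we used $\rho_y=O(\theta)$. Moreover,
\begin{equation}\label{LL}
L=\diag(\rho/c,1,\e)\,\cL\,\diag(c/\rho,1,\e)+O(\theta^\infty),
\end{equation}
where the error is multiplication by a smooth matrix. The only large term in the $L^2$ energy estimate for $\cL^*$ is the one displayed in \eqref{cL}. Treating it as a source, we get
\begin{equation}\label{loc}
\|\phi\|_0\le\theta^{-K}\big(\|L^*\phi\|_0+\|u_y\phi\|_0\big)\qquad\text{for }\phi\in\cH,\ \phi(0)=0 .
\end{equation}

\subsection{Construction of weights}
Let $\Psi^m$ denote the families of pseudodifferential operators in $(x,y)$, depending smoothly on $t$, with symbols in $S^m_{1,0}$ each of whose seminorms is $O(\theta^{-K})$ for some $K$. The constants in the symbolic calculus \cite[Chapter 18]{Hor} are controlled polynomially by finitely many seminorms, so the calculus holds in these classes. In particular, if $\mathsf B\in\Psi^0$ has a principal symbol bounded by $C_0\ge1$, the square root proof of G\aa rding's inequality gives
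\begin{equation}\label{gar}
|\re(\mathsf BX,X)|\le2C_0\|X\|^2+\theta^{-K}\|X\|_{H^{-1/2}}^2 .
\end{equation}
Let $g(\ell)=\langle\ell\rangle^m\langle\ell/R\rangle^{-n}$, with $m\in\R$, $n\ge0$ and $R\ge1$. Since $|g^{(k)}|\le C_kg\langle\ell\rangle^{-k}$, the calculus with the weight $g$ is uniform in $R$.

\begin{lemma}\label{lem:wt}
Let $\mathcal P$ be $\cL$ or $-\cL^*$. There is an operator $M(t)$ with $Mg(D)^{-1}\in\Psi^0$ such that, uniformly in $R$,
\begin{gather}
\|g(D)W\|\le\theta^{-K}\big(\|MW\|+\|g(D)W\|_{H^{-1}}\big),\label{ell}\\
\frac d{dt}\|MW\|^2\le2\re(M\mathcal PW,MW)+C\|MW\|^2+\theta^{-K}\|g(D)W\|^2_{H^{-1/2}} .\label{en}
\end{gather}
Moreover, $M\cA(\nabla_\e)=\cA'M$ modulo $\Psi^0g(D)$, where $\cA'\in\Psi^1$ is a skew-adjoint Fourier multiplier.
\end{lemma}

The point is that the constant $C$ in \eqref{en} does not depend on $\theta$.

\begin{proof}
Let $(\xi,\eta)$ be dual to $(x,y)$, and put $\bk=(k_1,k_2)=(\xi,\eta/\e)$. All homogeneous symbols are cut off near $(\xi,\eta)=0$. The characteristic roots are
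\[
H_j=u\xi+v\eta+jc|\bk|,\qquad j=0,\pm1,
\]
with unit eigenvectors $(0,-k_2,k_1)/|\bk|$ and $(1,\pm\bk/|\bk|)/\sqrt2$. Let $\mathsf O(\bk)$ be the orthogonal matrix with these rows, and let $\mathsf H$ be the self-adjoint part of $\Op(\diag H_j)$. Then
\[
\mathsf O\cL=(\pa_t+i\mathsf H+\Op(\mathsf b))\mathsf O\quad\text{modulo }\Psi^{-1},
\]
where $\mathsf b$ has order $0$ and consists of four contributions:
\begin{itemize}
\item Taking the self-adjoint part contributes multiples of $\dv\bu+j\nabla_\e c\cdot\bk/|\bk|=O(1)$.
\item The commutator of $\mathsf O$ with $c$ contributes $(\nabla_\e c\cdot\pa_\bk\mathsf O)\cA(\bk)\mathsf O^T=O(1)$.
\item The commutator of $\mathsf O$ with $\bu$ contributes a combination of the matrices $(\pa_{k_l}\mathsf O)\mathsf O^T$. These are antisymmetric, so their diagonals vanish.
\item The last contribution is $\mathsf OB\mathsf O^T$.
\end{itemize}
By \eqref{cL}, it follows that
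\begin{equation}\label{bjj}
\mathsf b_{00}=-S+O(1),\qquad\mathsf b_{jj}=\tfrac12S+O(1)\quad(j=\pm1),\qquad S:=\frac{u_y}\e\frac{k_1k_2}{|\bk|^2}.
\end{equation}
Let $\mathsf T\in\Psi^{-1}$ have zero diagonal and entries $i\mathsf b_{jl}/(H_l-H_j)$ for $j\ne l$. Replacing $\mathsf O$ by $(1+\mathsf T)\mathsf O$ removes the off-diagonal part of $\mathsf b$ and leaves \eqref{bjj} unchanged.

Let $\cX_j=\pa_t+\{H_j,\cdot\}$ be the derivative along the rays. Writing $H_j=uk_1+\e vk_2+jc|\bk|$ and using $c_y=O(\theta)$, we find
\begin{equation}\label{ray}
\cX_j\log|\bk|=-S+O(1),\qquad\cX_j\xi=-\pa_xH_j=O(|\bk|),\qquad\cX_jH_j=\pa_tH_j=O(|\bk|).
\end{equation}
Define
\[
\ell_0=(\xi^2+\eta^2)^{1/2},\qquad\ell_j=(\xi^2+H_j^2)^{1/2}\quad(j=\pm1).
\]
Then $\cX_j\log\ell_j=O(1)$ for each $j$. For $j=0$ this holds because $\nabla\bu=O(1)$. For $j=\pm1$ it follows from \eqref{ray}, because $\e|v|\le c/2$ makes $\ell_j$ uniformly comparable to $|\bk|$.

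Set $\mathsf w_0=|\bk|/\ell_0$ and $\mathsf w_j=(\ell_j/|\bk|)^{1/2}$ for $j=\pm1$. By \eqref{bjj} and \eqref{ray},
\[
\cX_j\log\big(\mathsf w_j\,g(\ell_j)\big)=\mathsf b_{jj}+O(1).
\]
Therefore $M=\Op\big(\diag(\mathsf w_jg(\ell_j))\big)(1+\mathsf T)\mathsf O$ satisfies
\[
M\cL=(\pa_t+i\mathsf H+\mathsf B)M\quad\text{modulo }\Psi^{-1}g(D),
\]
where $\mathsf B\in\Psi^0$ has principal symbol $O(1)$. Now \eqref{en} follows from \eqref{gar}. The ratios $\mathsf w_jg(\ell_j)/g(\ell_0)$ lie between $\theta^K$ and $\theta^{-K}$, so a parametrix gives \eqref{ell}. The last assertion holds with $\cA'=\Op(\diag(ij|\bk|))$.

The operator $-\cL^*$ has the form \eqref{cL} with $B$ replaced by $-B^T+O(1)$. This changes the sign of $S$ in \eqref{bjj}, so the same proof works with $1/\mathsf w_j$ in place of $\mathsf w_j$.
\end{proof}

Apply Gr\"onwall's inequality to \eqref{en}, and use \eqref{ell} and \eqref{LL}. The lower order terms are absorbed by means of $\theta^{-K}g\langle\ell\rangle^{-1/2}\le\frac12g+\theta^{-K'}\langle\ell\rangle^{-7}$. We obtain, uniformly in $R$,
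\begin{equation}\label{HF}
\|g(D)\phi\|_0\le\theta^{-K}\big(\|g(D)L^*\phi\|_0+\|\phi\|_{-7}\big)\qquad\text{for }\phi\in\cH,\ \phi(0)=0 .
\end{equation}

\section{Exclusion of resonant periods}\label{sec:6}

Let $\cH_0=\{\phi\in\cH:\phi(0)=\phi(T)=0\}$. On this space, the last term in \eqref{HF} can be removed for suitable $\theta$.

\begin{proposition}\label{prop:res}
There exist $N$ and a sequence $\theta\to0$ along which
\[
\|\phi\|_{-6}\le\theta^{-N}\|L^*\phi\|_{-6}\qquad\text{for all }\phi\in\cH_0 .
\]
\end{proposition}

\subsection{Quasimodes}
A \emph{quasimode} is a family $\phi\in\cH_0$, defined for all small $\theta$, such that
\begin{equation}\label{qm}
\theta^K\le\|\phi\|_0,\qquad\|\phi\|_4+\|\pa_t\phi\|_3\le\theta^{-K},\qquad\|L^*\phi\|_3=O(\theta^\infty).
\end{equation}

Suppose that Proposition \ref{prop:res} is false. We first show that a quasimode exists. For all small $\theta$ there are $\tilde\phi\in\cH_0$ and $R\ge1$ with
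\[
\|\tilde\phi\|_{-6}=1,\qquad\|L^*\tilde\phi\|_{-6}\le R^{-11},\qquad R^{-1}=O(\theta^\infty).
\]
Let $J=(1-R^{-2}\Delta)^{-5}$ and $\phi=J\tilde\phi$. Since $\|JL^*\tilde\phi\|_4\le R^{-1}$, estimate \eqref{HF} with $(m,n)=(4,10)$ gives $\|\phi\|_4\le\theta^{-K}$. With $(m,n)=(-6,0)$ it gives $\|\tilde\phi\|_{-7}\ge\theta^K$. As $\|\phi-\tilde\phi\|_{-7}\le CR^{-1}$, we get $\|\phi\|_0\ge\theta^K$. Next,
\[
L^*\phi=JL^*\tilde\phi+J[J^{-1},L^*]\phi,\qquad[J^{-1},L^*]=\sum_{j=1}^5R^{-2j}P_j,
\]
where $P_j$ is a differential operator in $(x,y)$ of order $2j$. The norm of $R^{-2j}J$ from $H^{4-2j}$ to $H^3$ is at most $R^{-1}$, so $\|L^*\phi\|_3=O(\theta^\infty)$. The bound on $\pa_t\phi$ follows from the equation. Thus \eqref{qm} holds.

The rest of this section shows that there is no quasimode.

\subsection{The associated linearized solution}
Write $(a_1,a_2)^\perp=(-a_2,a_1)$ and $\curl(a_1,a_2)=\pa_xa_2-\pa_ya_1$. Let $q=\rho^{-1}\curl(G\bu)$ be the potential vorticity. To $\phi=(\varphi,\bz)$ we associate $W=(\varrho,\bw)\in\cH_0$ by
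\begin{equation}\label{defW}
\varrho=-\dv\bz,\qquad G\bw=-\nabla\varphi-q\bz^\perp .
\end{equation}
A dot denotes differentiation in $\theta$ of the admissible family, or of the coefficients of $L$. The next lemma reflects the Hamiltonian structure of the Euler system. It is proved in the Appendix.

\begin{lemma}\label{lem:alg}
For a quasimode, the following hold up to errors $O(\theta^\infty)$ in $L^2(0,T;H^2)$:
\begin{equation}\label{adj}
D_t\varphi=h'\varrho,\qquad D_t\bz-\bz\cdot\nabla\bu+(\dv\bu)\bz=\rho\bw,\qquad LW=0 .
\end{equation}
Moreover, up to $O(\theta^\infty)$,
\begin{equation}\label{form}
\langle\dot LW,\phi\rangle=\iint\Big(-\rho w_2^2+\dot\rho\,G\bw\cdot\bw+2\varrho\,G\bw\cdot\dot\bu+h''\dot\rho\varrho^2-\rho\dot q\,\bz^\perp\!\cdot\bw+(\bz\cdot\nabla q)(\bz^\perp\!\cdot\dot\bu)\Big).
\end{equation}
\end{lemma}

\subsection{Sign of the derivative}
The first term in \eqref{form} comes from the transverse kinetic energy. We show that it dominates the others.

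\begin{lemma}\label{lem:sign}
For a quasimode and all small $\theta$, we have $\langle\dot LW,\phi\rangle\le-c_0\|\phi\|_0^2$, with $c_0>0$ independent of $\theta$.
\end{lemma}

\begin{proof}
The transport equations in \eqref{adj} give $\sup_t\|\phi\|\le C\|W\|_0+O(\theta^\infty)$. So we may normalize $\|W\|_0=1$ while keeping \eqref{qm}, and then $\phi$ is bounded in $L^\infty L^2$. We omit the errors $O(\theta^\infty)$, and take an arbitrary sequence $\theta\to0$. By \eqref{form}, it suffices to show along a subsequence that
\begin{equation}\label{goal}
\|\varrho\|_0+\|w_1\|_0+\|\bz\cdot\nabla q\|_0\to0,\qquad\iint\rho\dot q\,z_1w_2\to0 .
\end{equation}
Indeed, then $\|w_2\|_0\to1$ and $\langle\dot LW,\phi\rangle=-\iint\rho w_2^2+o(1)$.

Put $P=h'\varrho$. From $LW=0$ and \eqref{defW}, with remainders measured in space-time $L^2$,
\begin{gather}
D_tP+c^2\dv\bw=O(1),\qquad D_tw_1+P_x=O(1),\qquad\theta D_tw_2+P_y=O(\theta),\label{fw}\\
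\theta\pa_xw_2-\pa_yw_1=q\varrho-\bz\cdot\nabla q=O(1).\label{vort}
\end{gather}
The energy $E(t)=\int(h'\varrho^2+\rho w_1^2+\theta\rho w_2^2)$ vanishes at $t=0$, and $LW=0$ gives
\begin{equation}\label{E}
E'\le CE+C\|u_yw_1\|\,\|w_2\| .
\end{equation}
In particular, $w_1$ is bounded in $L^\infty L^2$.

\medskip\noindent$\bullet$ \textbf{(Weak limits).}
If $W'\in\cH$ and $L_0W'=(F_0,F_1,0)$, then $\langle LW',\phi\rangle=\langle W',L^*\phi\rangle\to0$. By Definition \ref{def:adm}(3), $\varphi\rightharpoonup0$ and $z_1\rightharpoonup0$. The first equation in \eqref{adj} gives $\varrho\rightharpoonup0$. By \eqref{defW}, any weak limit of $z_2$ is then independent of $y$. It is odd, hence zero. The second equation in \eqref{adj} now gives $\bw\rightharpoonup0$.

\medskip\noindent$\bullet$ \textbf{(Defect measure).}
We use the following facts from \cite{Ger,Tar}. A weakly null sequence $f$ in $L^2$ has, after extraction, a nonnegative matrix of measures $\mathfrak m$ on the cosphere bundle such that $\langle\Op(a)f,f\rangle\to\int\operatorname{tr}(a\,d\mathfrak m)$ for compactly supported symbols $a$ of degree $0$. If a first order differential expression in $f$ is precompact in $H^{-1}_{\rm loc}$, its symbol annihilates $\mathfrak m$.

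Apply this to $f=(P,\bw,\bz)$ on $(0,T)\times\R\times\T$, with dual variables $(\tau,\xi,\eta)$, and put $\tau'=\tau+u\xi+v\eta$. By \eqref{defW}, \eqref{adj}, \eqref{fw} and \eqref{vort}, the vectors in the range of $\mathfrak m$ satisfy, with coefficients taken at $\theta=0$,
\[
\tau'P+c^2(\xi w_1+\eta w_2)=0,\quad\tau'w_1+\xi P=0,\quad\eta P=\eta w_1=0,\quad\tau'\bz=0,\quad\xi z_1+\eta z_2=0 .
\]
Where $\eta\ne0$, these force $P=w_1=w_2=0$. Where $\eta=0$, they force $z_1=0$. Hence $z_1w_2\to0$ in distributions. Since $z_1$ is bounded in $L^\infty L^2$ and $\dot q\to0$ uniformly as $|x|\to\infty$, the last limit in \eqref{goal} follows.

The same relations show that the diagonal entries $\mathfrak m_P$ and $\mathfrak m_{w_1}$ are supported in
\[
\Sigma=\{\eta=0,\ \tau'^2=c^2\xi^2\},
\]
where $\xi\tau'\ne0$, and that $\mathfrak m_P=c^2\mathfrak m_{w_1}$.

\medskip\noindent$\bullet$ \textbf{(Estimate of $\varrho$ and $w_1$).}
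The set $\Sigma$ describes sound traveling along the layers. We show that shear refracts it away. Let $a$ be a real compactly supported symbol of degree $0$, supported in $\tau'\neq0$, and let $\mathsf p=c^{-2}-\xi^2/\tau'^2$. Let $A$ be a self-adjoint operator with compactly supported kernel and principal symbol $a\mathsf p$. All symbols in this step are bounded uniformly in $\theta$.

Apply $\Op(a/c^2)$ to the first equation in \eqref{fw} and $\Op(a\xi/\tau')$ to the second, and subtract. The terms in $w_1$ cancel at principal order, leaving
\[
D_tAP=-\Op(ia\eta)w_2+O(1).
\]
Since $\Op(ia\eta)$ is skew-adjoint up to a bounded operator, $\re\langle D_tAP,w_2\rangle=O(1)$. By the third equation in \eqref{fw},
\[
\langle[\pa_y,A]P,P\rangle=-2\re\langle AP,P_y\rangle=-2\theta\re\langle D_tAP,w_2\rangle+O(\theta)=O(\theta).
\]
Let $\theta\to0$. On $\Sigma$ we have $\mathsf p=0$ and $\eta=0$, and $c_y=0$ at $\theta=0$. So
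\[
0=\int\pa_y(a\mathsf p)\,d\mathfrak m_P=\int2a\,\frac{\xi^3}{\tau'^3}\,u_y\,d\mathfrak m_P .
\]
Since $a$ is arbitrary, $u_y\mathfrak m_P=0$, and therefore $u_yw_1\to0$ in $L^2_{\rm loc}$. As $w_1$ is bounded in $L^\infty L^2$ and $u_y\to0$ uniformly as $|x|\to\infty$, we get $\|u_yw_1\|_0\to0$. Now \eqref{E} gives $\sup_tE\to0$. Thus $\varrho$, $P$ and $w_1$ tend to $0$ in $L^2$.

\medskip\noindent$\bullet$ \textbf{(Estimate of $\bz\cdot\nabla q$).}
From $D_tq=0$ and \eqref{adj} we have $D_t(\rho^{-1}\bz\cdot\nabla q)=\bw\cdot\nabla q$. With $\mathsf g=(T-t)q_y$, this and \eqref{vort} give
\[
\iint\frac{(\bz\cdot\nabla q)^2}{2\rho}=\iint(T-t)(\bz\cdot\nabla q)(\bw\cdot\nabla q)=\iint\mathsf g\,w_2(\pa_yw_1-\theta\pa_xw_2)+o(1).
\]
The term containing $\theta\pa_xw_2$ is $O(\theta)$ after an integration by parts. For the other, we integrate by parts repeatedly, using \eqref{fw} and the strong convergence of $w_1$ and $P$. Up to $o(1)$,
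\[
\iint\mathsf g\,w_2\pa_yw_1=-\iint\mathsf g\,w_1\pa_yw_2=\iint\mathsf g\,w_1\Big(\pa_xw_1+\frac{D_tP}{c^2}\Big)=-\iint\frac{\mathsf g}{c^2}P\,D_tw_1=\iint\frac{\mathsf g}{c^2}PP_x=0 .
\]
This proves \eqref{goal}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:res}}
Suppose that a quasimode exists. Fix a large number $A$. The exponents $K$ below do not depend on $A$. For small $\theta$, put
\[
n=\lfloor\theta^{-A}\rfloor,\qquad\theta_j=\theta+j\theta^{3A}\quad(1\le j\le n).
\]
Let $\phi_j$ and $W_j$ correspond to $\theta_j$, and let $\Xi_j=\dot L_{\theta_j}W_j$. Then $\|\Xi_j\|_0\le\theta^{-K}$. By \eqref{qm} and \eqref{adj},
\[
\langle(L_{\theta_j}-L_{\theta_i})W_i,\phi_j\rangle=\langle W_i,L_{\theta_j}^*\phi_j\rangle-\langle L_{\theta_i}W_i,\phi_j\rangle=O(\theta^\infty).
\]
For $i\ne j$ we have $\theta^{3A}\le|\theta_i-\theta_j|\le\theta^{2A}$. So Taylor's formula and Lemma \ref{lem:sign} give
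\[
|\langle\Xi_i,\phi_j\rangle|\le\theta^{2A-K}\quad(i\ne j),\qquad|\langle\Xi_i,\phi_i\rangle|\ge\theta^K .
\]
For large $A$ this matrix is diagonally dominant. Let $\phi=\sum a_j\phi_j$, and pair it with $\Xi_i$ for an index $i$ maximizing $|a_i|$. We get
\[
\max_j|a_j|\le\theta^{-K}\|\phi\|_0 .
\]
In particular, the span $\mathcal V$ of the $\phi_j$ has dimension $n$.

For $\phi\in\mathcal V$ we also have $\|L_\theta^*\phi\|_3\le n\theta^{2A-K}\max|a_j|\le\theta^{A-K}\|\phi\|_0$. For large $A$, \eqref{HF} and the equation then give $\|\phi\|_3+\|\pa_t\phi\|_2\le\theta^{-K}\|\phi\|_0$. By the Sobolev embedding and \eqref{loc},
\[
\|\phi\|_{L^\infty}\le\theta^{-K}\|\phi\|_0,\qquad\|\phi\|_0\le\theta^{-K}\|u_y\phi\|_0\qquad\text{for all }\phi\in\mathcal V .
\]
Let $f_1,\dots,f_n$ be an $L^2$-orthonormal basis of $\mathcal V$. The first bound gives $\sum_j|f_j|^2\le\theta^{-K}$ pointwise. Since $u_y$ is bounded in $L^2$, the second gives
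\[
n=\sum_j\|f_j\|_0^2\le\theta^{-K}\iint u_y^2\sum_j|f_j|^2\le\theta^{-K'},
\]
with $K'$ independent of $A$. This is false for $A>K'$ and small $\theta$. \qed

\section{Proof of Proposition \ref{prop:sh}}\label{sec:7}

Let $\theta$ belong to the sequence of Proposition \ref{prop:res}. The exponents $K$ may now depend on $N$. Put $f=-\pa_tV-\cN(V,V)=O(\theta^\infty)$. We seek a small symmetric solution of
\begin{equation}\label{nl}
\cL X+\cN(X,X)=f,
\end{equation}
with no initial condition.

\subsection{A right inverse}
By \eqref{LL}, the estimate of Proposition \ref{prop:res} also holds for $\cL^*$, with another exponent. So for symmetric $F\in L^2H^6$, the functional $\cL^*\phi\mapsto\langle F,\phi\rangle$ on $\cL^*\cH_0$ is bounded in the norm of $L^2H^{-6}$. Extend it by zero on the orthogonal complement. This defines a linear operator $\cR$ on symmetric triples with
\begin{equation}\label{R}
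\cL\cR F=F,\qquad\|\cR F\|_6+\|\pa_t\cR F\|_5+\sup_t\|\cR F\|_{H^5}\le\theta^{-K}\|F\|_6 .
\end{equation}
The last two bounds follow from the first and the equation.

\subsection{Damping of low modes}
The term $\cN(X,X)$ loses a derivative, so we apply $\cR$ only to a smoothed source. Take $M$ from Lemma \ref{lem:wt} for $\cL$ and $g=\langle\ell\rangle^4$. Let $\mathsf S$ be the average of $1+M^*M$ over the group generated by complex conjugation and the reflection that defines symmetric triples. Then $\mathsf S\ge1$, it preserves symmetric triples, and on them
\[
(\mathsf SZ',Z)=(Z',Z)+\re(MZ',MZ).
\]
Its principal symbol is at least $\theta^K\ell_0^8$. So a parametrix and interpolation give
\[
E(Z):=(\mathsf SZ,Z)\ge\theta^K\|Z\|_{H^4}^2,\qquad\|\mathsf S^{-1}\|_{L^2\to H^8}\le\theta^{-K}.
\]
By \eqref{en} and interpolation of the $H^{7/2}$ norm, there is an exponent $K_0$ such that
\[
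\tfrac12\tfrac d{dt}E(Z)\le(\mathsf S\cL Z,Z)+CE(Z)+\theta^{-K_0}\|Z\|^2 .
\]
With $\cK=\theta^{-K_0}\mathsf S^{-1}$, this reads
\begin{equation}\label{damp}
\tfrac12\tfrac d{dt}E(Z)\le\big(\mathsf S(\cL+\cK)Z,Z\big)+CE(Z).
\end{equation}

We also have, for symmetric $X$ and $Z$,
\begin{equation}\label{ql}
|(\mathsf S\cN(X,Z),Z)|\le\theta^{-K}\|X\|_{H^4}\|Z\|_{H^4}^2 .
\end{equation}
Indeed, $\cN(X,Z)$ is a sum of terms $aQZ$, where $a$ is a real multiple of a component of $X$, and $Q$ is $\pa_x$, $\e^{-1}\pa_y$ or $\cA(\nabla_\e)$. The Kato-Ponce estimate for operators of order $4$ \cite[Section 3.6]{Tay} gives
\[
\|[M,a]QZ\|\le\theta^{-K}\big(\|a\|_{W^{1,\infty}}\|QZ\|_{H^3}+\|a\|_{H^4}\|QZ\|_{L^\infty}\big).
\]
By Lemma \ref{lem:wt}, $MQ=Q'M$ modulo $\Psi^4$, where $Q'$ is a skew-adjoint Fourier multiplier of order one. Finally, $2\re(aQ'MZ,MZ)=([a,Q']MZ,MZ)$, and $[a,Q']$ has norm at most $\theta^{-K}\|a\|_{H^4}$ on $L^2$. This proves \eqref{ql}.

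\subsection{Fixed point}
For large $A$, let $\mathcal C$ be the set of symmetric $\bar Z$ with
\[
\|\bar Z\|_{L^\infty H^4}+\|\pa_t\bar Z\|_3\le\theta^A .
\]
It is convex and weakly compact in $L^2H^4\cap H^1H^3$. Given $\bar Z\in\mathcal C$, set $\bar W=\cR\cK\bar Z$ and $\bar X=\bar Z+\bar W$. By \eqref{R}, $\sup_t\|\bar W\|_{H^5}\le\theta^{A-K}$. Let $Z\in C([0,T];H^4)$ be the unique solution of
\[
(\cL+\cK)Z+\cN(\bar X,Z)=f-\cN(\bar X,\bar W),\qquad Z(0)=0 .
\]
This is a linear symmetric hyperbolic system, perturbed by the bounded operator $\cK$. For large $A$, estimates \eqref{damp} and \eqref{ql} (justified by the usual regularization) and Gr\"onwall's inequality give
\[
\|Z\|_{L^\infty H^4}+\|\pa_tZ\|_3\le\theta^{-K}\|f-\cN(\bar X,\bar W)\|_4\le\theta^{2A-K'}\le\theta^A .
\]
So $\bar Z\mapsto Z$ maps $\mathcal C$ into itself. It is weakly continuous: $\cR\cK$ is linear and bounded, the products pass to the limit by local compactness, and the linear problem has a unique solution.

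The Schauder-Tychonoff theorem gives a fixed point $Z$. Since $\cL\cR\cK Z=\cK Z$, the function $X=Z+\cR\cK Z$ solves \eqref{nl}, and $\sup_t\|X\|_{H^4}\le\theta^{A-K}$. Thus $V+X$ is an exact $H^4$ solution on $[0,T]$.

With $\theta$ fixed, replace $X(0)$ by a sufficiently close symmetric element of $H^\infty$. Continuous dependence on the data and persistence of regularity for symmetric hyperbolic systems \cite{Kato,Maj} give a smooth symmetric solution on $[0,T]$ with the same bound. Returning to the variables $(\rho,u,v)$, with $A$ large, we obtain Proposition \ref{prop:sh}. This completes the proofs of Theorems \ref{thm:euler} and \ref{thm:main}. \qed

\appendix
\section{Proof of Lemma \ref{lem:alg}}

Let $\omega=\rho q=\curl(G\bu)$. We have
\[
GD_t\bu+\nabla h=\pa_tG\bu+\omega\bu^\perp+\nabla\big(\tfrac12G\bu\cdot\bu+h\big).
\]
Taking the curl and using the continuity equation gives $D_tq=O(\theta^\infty)$. Linearizing gives
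\begin{equation}\label{Lform}
LW=\Big(\pa_t\varrho+\dv(\varrho\bu+\rho\bw),\ \ \pa_tG\bw+\omega\bw^\perp+\curl(G\bw)\bu^\perp+\nabla(\bu\cdot G\bw+h'\varrho)\Big).
\end{equation}
Put $\psi=\bu^\perp\!\cdot\bz$, $\nabla^\perp=(-\pa_y,\pa_x)$, and
\[
\mathbf Z:=\pa_t\bz+\nabla^\perp\psi+\bu\dv\bz=D_t\bz-\bz\cdot\nabla\bu+(\dv\bu)\bz .
\]
Integration by parts in \eqref{Lform}, followed by \eqref{defW}, yields
\[
-L^*\phi=\big(D_t\varphi+h'\dv\bz,\ G\mathbf Z+\rho\nabla\varphi+\omega\bz^\perp\big)=\big(D_t\varphi-h'\varrho,\ G(\mathbf Z-\rho\bw)\big).
\]
This proves the first two equations in \eqref{adj}. From now on we omit terms $O(\theta^\infty)$.

The divergence of $\mathbf Z=\rho\bw$ is the first component of $LW=0$. For the second component, note that
\[
\pa_t\varphi=h'\varrho+\bu\cdot G\bw-q\psi,\qquad\pa_t\bz^\perp=\rho\bw^\perp+\varrho\bu^\perp+\nabla\psi,\qquad\curl(G\bw)=q\varrho-\bz\cdot\nabla q .
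\]
Inserting these in $\pa_tG\bw=-\nabla\pa_t\varphi-\pa_t(q\bz^\perp)$, we find that the second component of \eqref{Lform} equals
\[
\psi\nabla q-(\bz\cdot\nabla q)\bu^\perp-q_t\bz^\perp=-(D_tq)\bz^\perp=0 .
\]

Finally, differentiate the coefficients of \eqref{Lform} in $\theta$ and pair with $\phi$. The terms in which the explicit factor $G$ is differentiated give
\[
\iint\bz\cdot\big(\pa_t\dot G\bw+\curl(\dot G\bw)\bu^\perp+\nabla(\bu\cdot\dot G\bw)\big)=-\iint\dot G\bw\cdot\mathbf Z=-\iint\rho w_2^2 .
\]
Using $-\nabla\varphi=G\bw+q\bz^\perp$, the remaining terms give
\[
\iint\Big((G\bw+q\bz^\perp)\cdot(\varrho\dot\bu+\dot\rho\bw)-\dot\omega\,\bz^\perp\!\cdot\bw-(q\varrho-\bz\cdot\nabla q)\,\bz^\perp\!\cdot\dot\bu+\varrho\,(\dot\bu\cdot G\bw+h''\dot\rho\varrho)\Big).
\]
Since $\dot\omega-q\dot\rho=\rho\dot q$, the sum is \eqref{form}. \qed

\end{document}
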